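\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{AAA}{Theorem A}
\newtheorem*{BBB}{Theorem B}
\newtheorem*{CCC}{Theorem C}
\newtheorem*{DDD}{Theorem D}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\kl}{\underline k}
\newcommand{\ku}{\overline k}
\newcommand{\Id}{{\rm Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\noindent{\bf Proof.\ }}

\begin{document}

\title[Partial regularity in Monge's problem]{Partial regularity in Monge's problem for separated bodies in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2010 {\it Mathematics Subject Classification.} Primary 35J96, Secondary 49Q20, 35B65.}

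\begin{abstract}
We study Monge's mass transfer problem, with the Euclidean distance as cost, between two bodies lying on opposite sides of a hyperplane. This cost is outside the partial regularity theory of optimal transport, and the existing continuity theorems for it are planar. We treat the transport segments as light rays crossing the hyperplane. Their directions are given by a function which is supported by hyperboloids of revolution and solves a nonlocal equation of Monge-Amp\`ere type. We prove a small perturbation theorem for this equation. It follows that in every dimension, for H\"older densities on convex domains or on arbitrary $C^2$ domains, the monotone optimal map is a locally bi-H\"older homeomorphism between open subsets of full measure. The transport density is locally H\"older continuous in an open set which carries all of its mass.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
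\tableofcontents

\section{Introduction}

Let $\U,\V\subset\R^{n+1}$, $n\ge1$, be bounded open sets whose closures lie strictly on opposite sides of a hyperplane $\Pi$. After a rigid motion and a dilation we have $\Pi=\{X^{n+1}=0\}$ and
\begin{equation}\label{sep}
\ol\U\subset\{|X|<L,\ X^{n+1}\le-1\},\qquad \ol\V\subset\{|X|<L,\ X^{n+1}\ge1\}
\end{equation}
for some $L$. We identify $\Pi$ with $\R^n$. Let $f$ and $g$ be bounded measurable functions, positive in $\U$ and $\V$ respectively and zero elsewhere, with $\int f=\int g$. Monge's problem is to find
\begin{equation}\label{MP}\tag{\bf MP}
\min\Big\{\int_\U|T(X)-X|f(X)\,dX\ :\ T_\#(f\,dX)=g\,dX\Big\}.
\end{equation}

In Kantorovich's relaxation one minimises $\int|Z-X|\,d\gamma$ among plans $\gamma$, that is, measures with marginals $f$ and $g$. By duality there is a $1$-Lipschitz function $u$, called a {\it potential}, such that $\gamma$ is optimal if and only if
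\begin{equation}\label{dual}
u(Z)-u(X)=|Z-X|\quad\text{for all }(X,Z)\in\operatorname{spt}\gamma,
\end{equation}
see \cite{Amb}. For such pairs we call $[X,Z]$ a {\it transport segment}. Optimal maps exist \cite{EG,TW,CFM,Amb}, but they are not unique. An optimal map is {\it monotone} if, after a null set is discarded, $(T(X)-T(X'))\cdot(X-X')\ge0$ whenever these four points are collinear. There is exactly one monotone optimal map \cite{FM}. The {\it transport density} $\sigma$ is defined by
\begin{equation}\label{sigma}
\int\varphi\,\sigma=\int\Big(\int_{[X,Z]}\varphi\,d\mathcal H^1\Big)d\gamma(X,Z),\qquad\varphi\in C(\R^{n+1}),
\end{equation}
and does not depend on the optimal plan \cite{Amb,FM}. We address the following question.

\subsection*{Problem}{\it Let $f$ and $g$ be H\"older continuous in $\U$ and $\V$. Are the monotone optimal map and the transport density continuous outside a closed set which carries no mass?}

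\medskip

For the quadratic cost, partial regularity of optimal maps was proved by Figalli and Kim \cite{FK}; see \cite{CLLLW} for a recent bound on the dimension of the singular set. De Philippis and Figalli \cite{DF} proved it for all smooth twisted costs with nondegenerate mixed Hessian. The cost $|Z-X|$, which Monge proposed in 1781, is not twisted and its mixed Hessian is singular everywhere. The position of $T(X)$ on its line depends on the mass along the whole line and on the second derivatives of $u$, which a priori are merely measurable.

Our approach has an analogue in geometric optics. For $X\notin\Pi$ the graph of
\begin{equation}\label{hyp}
d_X(y)=|X-y|,\qquad y\in\Pi,
\end{equation}
is a sheet of a hyperboloid of revolution. By \eqref{dual}, at the point where a transport segment $[X,Z]$ crosses $\Pi$, the trace of $u$ is touched from above by $u(X)+d_X$ and from below by $u(Z)-d_Z$. Envelopes of hyperboloids were used by Karakhanyan \cite{K} to construct surfaces refracting a parallel beam. Three devices from that paper have counterparts here. The first is the description of rays by a stretch parameter, which turns the energy balance into a Monge-Amp\`ere type equation; see also \cite{KW}. The second is the sliding of the focus of a supporting hyperboloid along its ray. The third is a Legendre-like transform, which shows that almost every focus has a single contact point.

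\section{Main theorems}

For $p\in\R^n$ with $|p|<1$ put
\[
q=\sqrt{1-|p|^2},\qquad Y(p)=(p,q),\qquad G(p)=\Id-p\otimes p.
\]
For a symmetric matrix $A$ let $\kappa_1(p,A)\le\dots\le\kappa_n(p,A)$ be the eigenvalues of $G(p)^{-1}A$, and set
\begin{equation}\label{J}
J(p,A,s)=q\prod_{i=1}^n(1+s\kappa_i)_+ .
\end{equation}
Thus $J=q^{-1}\det(G+sA)$ if $G+sA>0$, and $J=0$ otherwise. For $k\in\R$ we define
\begin{align*}
I^+(x,p,A,k)&=\int_{\{s>0,\ 1+sk>0\}}g(x+sY(p))\,J(p,A,s)\,ds,\\
I^-(x,p,A,k)&=\int_{\{s<0,\ 1+sk>0\}}f(x+sY(p))\,J(p,A,s)\,ds.
\end{align*}
Suppose that $w\in C^{1,1}(\R^n)$ satisfies
\begin{equation}\label{wbd}
|Dw|\le\ell<1,\qquad -\Id\le D^2w\le\Id .
\end{equation}
For $y\ne x$ we introduce the quotients
\begin{equation}\label{k}
k(x,p;y)=\frac{2\,[w(y)-w(x)-p\cdot(y-x)]}{|y-x|^2-(w(y)-w(x))^2},\qquad k(x,y)=k(x,Dw(x);y),
\end{equation}
and write $\kl(x)=\inf_yk(x,y)$ and $\ku(x)=\sup_yk(x,y)$. The {\it ray} through $x$ is
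\[
R_x=\{\Psi(x,s):\ 1+s\kl(x)\ge0,\ 1+s\ku(x)\ge0\},\qquad\Psi(x,s)=x+sY(Dw(x)).
\]
At every point where $Dw$ is differentiable we define the {\it flux}
\[
m(x)=I^+\big(x,Dw(x),D^2w(x),\kl(x)\big).
\]

\begin{AAA}
There are $\ell=\ell(L)<1$ and a function $w$ satisfying \eqref{wbd} such that
\begin{itemize}
\item[$\bf1^\circ$] every transport segment lies in $R_x$, where $x$ is the point at which it crosses $\Pi$,
\item[$\bf2^\circ$] $\int_\Pi m=\int g$, and almost everywhere in $\Pi$
\begin{equation}\label{eq}
I^+(x,Dw,D^2w,\kl)=I^-(x,Dw,D^2w,\ku).
\end{equation}
\end{itemize}
\end{AAA}

From now on $w$ denotes this function. That mass is balanced on almost every ray is classical \cite{EG,TW,CFM}. The point of Theorem A is that the ends of the rays are expressed through $w$, so that \eqref{eq} is a closed equation. It is nonlocal, because a ray may end inside $\U$ or $\V$ on meeting another ray. The terms $\kl$ and $\ku$ scale like $D^2w$, so they are not of lower order.

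The dependence of \eqref{eq} on $(x,Dw)$ is governed by the restrictions of $f$ and $g$ to lines. Fix $\alpha\in(0,1)$.

\begin{definition}\label{def-H}
The H\"older condition holds at $x_0\in\Pi$ if there is $\chi\in C_c^\infty(\R^{n+1})$, $0\le\chi\le1$, equal to $1$ near $R_{x_0}\cap\{|X|\le L\}$, such that both $h=\chi f$ and $h=\chi g$ satisfy
\begin{equation}\label{H}
\int_\R|h(x+sY(p))-h(x'+sY(p'))|\,ds\le C(|x-x'|+|p-p'|)^\alpha
\end{equation}
for all $(x,p)$ and $(x',p')$ near $(x_0,Dw(x_0))$.
\end{definition}

We say that $(\V,g)$ is {\it of class $\alpha$} if $g$ is uniformly $\alpha$-H\"older in $\V$ and at least one of the following holds:
\begin{eqnarray}
&&\V\text{ is convex},\label{ca}\\
&&\V\text{ has $C^2$ boundary and }\alpha\le1/2,\label{cb}\\
&&g\text{ is $\alpha$-H\"older in the whole of }\R^{n+1}.\label{cc}
\end{eqnarray}
The same terminology applies to $(\U,f)$. The restriction $\alpha\le1/2$ in \eqref{cb} accounts for rays which graze the boundary. In \eqref{cc} the density vanishes on the boundary and the open set is arbitrary. We require neither connectedness nor a positive lower bound for the densities.

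\begin{BBB}
Let $(\U,f)$ and $(\V,g)$ be of class $\alpha$. Then the H\"older condition holds at almost every point of $\{m>0\}$.
\end{BBB}

The next theorem is the core of the paper.

\begin{CCC}
Suppose that $Dw$ is differentiable at $x_0$, that $m(x_0)>0$, and that the H\"older condition holds at $x_0$. Then $w$ is $C^{2,\alpha}$ in a neighbourhood of $x_0$.
\end{CCC}

For local equations, statements of this type are due to Savin \cite{Sav}, and they were used for partial regularity in \cite{ASS}. We follow the scheme of approximation by quadratic polynomials from \cite{Caf,Sav}, and we use sliding paraboloids as in \cite{Sav}. The new step is the control of $\kl$ and $\ku$. When $w$ is close to a quadratic polynomial, a nearby point $y$ can cut off a ray only close to a focal point. There $J$ vanishes, so little mass is lost. A distant point $y$ may cut off much mass, but it cuts all neighbouring rays at nearly the same place. In Lemma \ref{lem-freeze} we show that these two effects together cover all distances.

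We can now state the main result.

\begin{DDD}
Let $n\ge1$, let \eqref{sep} hold, and let $(\U,f)$ and $(\V,g)$ be of class $\alpha$.
\begin{itemize}
\item[$\bf1^\circ$] There are open sets $\U'\subset\U$ and $\V'\subset\V$ with $|\U\setminus\U'|=|\V\setminus\V'|=0$ such that the monotone optimal map has a representative $T$ which is a homeomorphism of $\U'$ onto $\V'$. Both $T$ and $T^{-1}$ are locally $C^{0,\alpha}$.
\item[$\bf2^\circ$] There is an open set $\mathcal R\supset\U'\cup\V'$ such that $\sigma=0$ a.e.\ outside $\mathcal R$, while in $\mathcal R$ the density $\sigma$ is positive and locally $C^{0,\alpha}$. Every potential is locally $C^{2,\alpha}$ in $\mathcal R$.
\end{itemize}
\end{DDD}

The closest earlier result is that of Fragal\`a, Gelli and Pratelli \cite{FGP}. For continuous positive densities with disjoint compact convex supports in the plane, they proved that $\sigma$ is continuous and that $T$ is continuous away from the endpoints of the rays. Li, Santambrogio and Wang \cite{LSW2} proved continuity of $T$ under other conditions on the domains and densities, again in the plane. Counterexamples to Lipschitz, H\"older and Sobolev estimates are given in \cite{LSW1,CI,Dw}, where the regularity problem is recorded as open. The lack of continuity across rays is also a difficulty in the recent work \cite{NZ} on entropic regularisation. We know of no published continuity theorem for $T$ or $\sigma$ in dimension three or more.

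Two disjoint compact convex sets can always be placed as in \eqref{sep}. Hence Theorem D covers the geometry of \cite{FGP} in all dimensions, and it also covers nonconvex bodies. It has two limitations: we do not claim that every ray is regular, and we do not treat supports which cannot be separated by a hyperplane.

Some exceptional set is needed, as one sees by taking $\U$ connected and $\V$ disconnected. The exponent $\alpha$ cannot be improved in the convex case. Indeed, let $Q\subset\R^n$ be a cube, $\U=Q\times(-2,-1)$, $\V=Q\times(1,2)$, $f=1$ and $g(x,t)=1+h(x)(t-\frac32)$ with $|h|\le1$. The transport is vertical, and in $\V$
\[
\sigma(x,t)=(2-t)\big(1+\tfrac12(t-1)h(x)\big).
\]
One may choose $h\in C^{0,\alpha}$ having no better exponent on any open set.

Section \ref{sec-form} collects the formulae for rays and for the integrals $I^\pm$. Theorems A and B are proved in Sections \ref{sec-A} and \ref{sec-B}. In Section \ref{sec-freeze} we freeze the nonlocal terms and obtain linear inequalities at contact points. Section \ref{sec-appr} shows that such inequalities force convergence to a solution of a linear equation. The last two sections contain the proofs of Theorems C and D.

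\section{Notations}
\begin{tabbing}
$C,\ c,\ C_N$\hspace{1.2cm}\=positive constants; $C_N$ may depend on a parameter $N$,\\
$X,Z$\>points of $\R^{n+1}$,\\
$x,y,z$\>points of $\Pi=\R^n$,\\
$B_r(z),\ B_r$\>open balls in $\R^n$ with centres $z$ and $0$,\\
$|E|$\>Lebesgue measure of a set $E$,\\
$|A|$\>operator norm of a symmetric matrix $A$,\\
$t_+$\>$\max(t,0)$,\\
$\ell'$\>$(1+\ell)/2$,\\
${\rm II}$\>second fundamental form.
\end{tabbing}
Rademacher's theorem and the area formula for Lipschitz maps \cite{EvG} are used freely.

\section{Main formulae}\label{sec-form}

In this section $w$ may be any function satisfying \eqref{wbd}. The denominator in \eqref{k} is then at least $(1-\ell^2)|y-x|^2$, and $|k(x,y)|\le(1-\ell^2)^{-1}$.

\subsection{Supporting hyperboloids}

\begin{lemma}\label{lem-ray}
If $X^{n+1}>0$, then $X\in R_x$ if and only if $x$ minimises $w+d_X$. If $X^{n+1}<0$, then $X\in R_x$ if and only if $x$ maximises $w-d_X$. The set $\{(x,X):X\in R_x\}$ is closed. If $1+s\kl(x)>0$ and $1+s\ku(x)>0$, then $R_x$ is the only ray containing $\Psi(x,s)$.
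\end{lemma}

\pr The first order condition for either extremum says that $X=\Psi(x,s)$, where $s$ has the sign of $X^{n+1}$. Put $p=Dw(x)$, $h=y-x$ and $\delta=w(y)-w(x)$. The extremal property means that for all $y$
\[
|X-y|\ge s-\delta\quad(s>0),\qquad|X-y|\ge\delta-s\quad(s<0).
\]
Since $|X-y|\ge|h|-|s|$ and $|\delta|\le|h|$, in each case the other of these two inequalities holds automatically. So the extremal property is equivalent to $|X-y|^2\ge(s-\delta)^2$. As $|X-y|^2=s^2-2s\,p\cdot h+|h|^2$, this reads
\begin{equation}\label{rayineq}
|h|^2-\delta^2+2s(\delta-p\cdot h)\ge0,
\end{equation}
that is, $1+sk(x,y)\ge0$. Condition \eqref{rayineq} is closed in $(x,s)$. If it is strict for all $y\neq x$ and $s\ne0$, then $x$ is the only extremum point. For $s=0$ the last claim is obvious.\qed

\subsection{The Jacobian}

Let $Dw$ be differentiable at $x$, and put $p=Dw(x)$, $A=D^2w(x)$. Since $G^{-1}=\Id+q^{-2}p\otimes p$,
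\[
\det D\Psi=\det\begin{pmatrix}\Id+sA&p\\-sq^{-1}p^TA&q\end{pmatrix}=q\det(\Id+sG^{-1}A).
\]
Moreover $k(x,x+th)\to Ah\cdot h/(Gh\cdot h)$ as $t\to0$. Therefore
\begin{equation}\label{jac}
\kl(x)\le\kappa_1\le\kappa_n\le\ku(x),\qquad\det D\Psi(x,s)=J(p,A,s)\quad\text{if }\Psi(x,s)\in R_x .
\end{equation}

\subsection{Dependence of $k$ on the base point}

The numerator and denominator of $k(x,y)$ are $O(|y-x|^2)$, and their gradients in $x$ are $O(|y-x|)$. Hence $|D_xk(x,y)|\le C/|y-x|$. Since $k(z,p;y)$ is affine in $p$, we get
\begin{equation}\label{klip}
|k(x,y)-k(z,p;y)|\le C\,\frac{|x-z|+|p-Dw(z)|}{|y-z|}\qquad\text{if }|y-z|\ge2|x-z|,\ y\ne z.
\end{equation}

\subsection{The integrals $I^\pm$}

\begin{lemma}\label{lem-I}
Let $|p|\le\ell'$, and let all matrices below have norm at most $3$. We omit the arguments of $I^\pm$ which are kept fixed.
\begin{itemize}
\item[(i)] $I^+$ is nondecreasing and $I^-$ is nonincreasing, both in $A$ and in $k$.
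\item[(ii)] If $\eta\ge0$ and $k,k'\ge\kappa_1(p,A)-\eta$, then
\[
|I^+(k)-I^+(k')|\le C\eta\min(\eta,|k-k'|).
\]
The same bound holds for $I^-$ if $k,k'\le\kappa_n(p,A)+\eta$. In particular $I^\pm$ are continuous in $k$.
\item[(iii)] There are symmetric matrices $a^\pm=a^\pm(x,p,A,k)$ such that
\[
|I^\pm(A+H)-I^\pm(A)\mp\tr(a^\pm H)|\le C|H|^2,\qquad c\,I^\pm(A)\,\Id\le a^\pm\le C\,\Id.
\]
\item[(iv)] On a set of pairs $(x,p)$ where $f$ and $g$ satisfy \eqref{H}, the functions $I^\pm$ are $\alpha$-H\"older in $(x,p)$, uniformly in $A$ and $k$.
\end{itemize}
The constants in (ii) and (iii) depend only on $n,L,\ell$ and upper bounds for $f,g$.
\end{lemma}

\pr We treat $I^+$; the case of $I^-$ is symmetric. By \eqref{sep} only $s\in[1,C]$ contribute. Note also that the $\kappa_i$ are bounded Lipschitz functions of $(p,A)$.

Part (i) follows from the monotonicity of the determinant on positive matrices. Part (iv) holds because $J$ is bounded and Lipschitz in $p$.

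For (ii) let $k<k'$. The difference is an integral over those $s$ for which $k\le-1/s<\min(k',\kappa_1)$. In $[1,C]$ these $s$ form a set of length at most $C\min(\eta,k'-k)$. On this set $0<1+s\kappa_1\le s(\kappa_1-k)\le C\eta$, so $J\le C\eta$.

For (iii) we compare $J(p,A+H,s)$ with
\[
q^{-1}\det(G+sA+sH)\,{\bf1}_{\{G+sA>0\}}.
\]
They differ only if $-1/s$ lies between $\kappa_1(p,A)$ and $\kappa_1(p,A+H)$. These $s$ form a set of length $O(|H|)$, on which both expressions are $O(|H|)$. The second expression is a polynomial in $H$. This gives the expansion, with
\[
a^+=\int_{\{s>0,\ 1+sk>0,\ G+sA>0\}}s\,g(x+sY)\,J(p,A,s)\,(G+sA)^{-1}ds .
\]
The matrix $J(G+sA)^{-1}$ is $q^{-1}$ times a cofactor matrix, so it is bounded. It is also at least $cJ\,\Id$.\qed

\section{The Legendre-like transform: Proof of Theorem A}\label{sec-A}

\subsection{Construction of $w$}

Let $\ell=2L/\sqrt{4L^2+1}$. For $X\in\ol\U\cup\ol\V$ we have $0\le D^2d_X\le\Id$ in $\R^n$ and $|Dd_X|\le\ell$ in $B_L$. Put
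\[
\tilde d_X(y)=\inf_h\,[d_X(y-h)+\ell|h|].
\]
This function is convex and $\ell$-Lipschitz, and $D^2\tilde d_X\le\Id$. Also $\tilde d_X\le d_X$, with equality in $B_L$. Take a potential $u$ and define
\[
w^+=\min_{X\in\ol\U}\,[u(X)+\tilde d_X],\qquad w^-=\max_{Z\in\ol\V}\,[u(Z)-\tilde d_Z].
\]
The convex function $\tilde d_X+\tilde d_Z$ has a local minimum at the point of $B_L$ where $[X,Z]$ crosses $\Pi$. Hence $\tilde d_X+\tilde d_Z\ge|Z-X|\ge u(Z)-u(X)$ everywhere, and $w^-\le w^+$.

We insert a $C^{1,1}$ function between $w^-$ and $w^+$, as in Ilmanen's lemma; see \cite{Ber}. Let $W$ be the convex envelope of $V=w^++\frac12|x|^2$, and put $w=W-\frac12|x|^2$. Since $w^-+\frac12|x|^2$ is convex, $w^-\le w\le w^+$. Since $D^2V\le2\,\Id$, the convex function $\frac12[W(x+h)+W(x-h)]-|h|^2$ lies below $V$, and hence below $W$. Thus $-\Id\le D^2w\le\Id$. Finally, the operation $w^+\mapsto w$ is monotone and commutes with translations and with adding constants. So it preserves the Lipschitz bound, and \eqref{wbd} holds.

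Let $[X,Z]$ be a transport segment crossing $\Pi$ at $x$. Then
\[
u(Z)-d_Z\le w\le u(X)+d_X,
\]
and by \eqref{dual} both inequalities are equalities at $x$. Lemma \ref{lem-ray} gives $X,Z\in R_x$, which proves $\bf1^\circ$.

\subsection{The balance equation}

For $Z^{n+1}>0$ consider the Legendre-like transform
\[
w^*(Z)=\min_{y\in\Pi}\,[w(y)+|Z-y|].
\]
The minimum is attained because $\ell<1$, and $w^*$ is $1$-Lipschitz. If $w^*$ is differentiable at $Z$ and $x$ is a minimum point, then $Dw^*(Z)=(Z-x)/|Z-x|$, and this determines $x$. By Lemma \ref{lem-ray}, almost every $Z$ in the upper half-space therefore lies on exactly one ray $R_{\pi(Z)}$. The same holds in the lower half-space, where one uses $\max_y[w(y)-|X-y|]$.

Let $E\subset\Pi$ be a Borel set. The area formula and \eqref{jac} give
\begin{equation}\label{area}
\int_EI^+(x,Dw,D^2w,\kl)\,dx=\int_{\pi^{-1}(E)}g,\qquad\int_EI^-(x,Dw,D^2w,\ku)\,dx=\int_{\pi^{-1}(E)}f.
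\end{equation}
If $\gamma$ is an optimal plan, then $\pi(X)=\pi(Z)$ for $\gamma$-a.e.\ $(X,Z)$ by $\bf1^\circ$. So the two right hand sides agree, and $\bf2^\circ$ follows.\qed

\section{Proof of Theorem B: Verifying the H\"older condition}\label{sec-B}

\subsection{Grazing rays}

\begin{lemma}\label{lem-graze}
Let $S\subset\{X^{n+1}\ge1\}$ be a compact $C^2$ hypersurface with unit normal $\nu$. Then for almost every $x$ there is no point $Z\in R_x\cap S$ at which
\begin{equation}\label{graze}
\nu\cdot Y=0\quad\text{and}\quad{\rm II}(Y,Y)=0,\qquad\text{where }Y=Y(Dw(x)).
\end{equation}
The same is true if $S\subset\{X^{n+1}\le-1\}$.
\end{lemma}

\pr The two cases are symmetric, and we treat the first. Let $\mathcal T$ be the compact set of all pairs $(Z,Y)$ as in \eqref{graze}. In $Z=x+sY$, both $s=Z^{n+1}/Y^{n+1}\ge1$ and $x$ are smooth functions of $(Z,Y)$.

1) We show that $\mathcal T$ is locally a Lipschitz image of a subset of $\R^n$. Take two pairs and write $\Delta Z=Z'-Z$, $\Delta Y=Y'-Y$. Adding the two minimality relations from Lemma \ref{lem-ray} gives $s+s'\le|Z'-x|+|Z-x'|$. Moreover
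\[
|Z'-x|\le s+Y\cdot\Delta Z+\tfrac12|\Delta Z|^2,\qquad|Z-x'|\le s'-Y'\cdot\Delta Z+\tfrac12|\Delta Z|^2.
\]
Hence $\Delta Y\cdot\Delta Z\le|\Delta Z|^2$, and for $0<\lambda<\frac14$
\begin{equation}\label{minty}
|\Delta Z-\lambda\Delta Y|^2\ge\tfrac12|\Delta Z|^2+\lambda^2|\Delta Y|^2 .
\end{equation}
Fix $Z_0\in S$ with normal $\nu_0$, and let $\eta>0$. If $Z,Z'$ are close enough to $Z_0$, then $|\nu_0\cdot\Delta Z|\le\eta|\Delta Z|$. Since $\nu\cdot Y=\nu'\cdot Y'=0$, we also have
\[
|\nu_0\cdot\Delta Y|=|(\nu_0-\nu)\cdot\Delta Y+(\nu-\nu')\cdot Y'|\le\eta|\Delta Y|+C|\Delta Z|.
\]
For small $\lambda$ and $\eta$, the $\nu_0$-component of $\Delta Z-\lambda\Delta Y$ is thus at most half the length of this vector. By \eqref{minty}, $(Z,Y)$ is a Lipschitz function of the projection of $Z-\lambda Y$ onto $\nu_0^\perp$. This is a form of Minty's parametrisation.

2) Suppose that the points $x$ arising from one such parametrisation fill a set of positive measure. Extend the parametrisation to a Lipschitz map on $\R^n$. By the area formula, there is a density point of the parameter set at which this map is differentiable, the differential $dx$ is invertible, and $Dw$ is differentiable at the corresponding $x$. Identities valid on $\mathcal T$ may be differentiated at this point.

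We have $dZ=dx+s\,dY+Y\,ds$ and $Y\cdot dY=0$. So for two directions of differentiation the expression
\[
d_1Z\cdot d_2Y=D^2w\,d_1x\cdot d_2x+s\,d_1Y\cdot d_2Y
\]
is symmetric. Let $\mathsf P$ be the orthogonal projection onto $Y^\perp$. Since $\mathsf P\,dZ-s\,dY=\mathsf P\,dx$ and $\mathsf P$ is injective on $\Pi$, the pairs $(\mathsf P\,dZ,dY)$ fill an $n$-dimensional subspace $\Lambda$ of $Y^\perp\times Y^\perp$. By the symmetry above, $\Lambda$ is Lagrangian, so it equals its symplectic orthogonal complement.

The relation $\nu\cdot dZ=0$ says that $(0,\nu)$ lies in this complement. Hence in some direction $dY=\nu$ and $dZ=tY$ for a real number $t$. Differentiating $\nu(Z)\cdot Y=0$ in that direction gives $t\,D\nu(Y)\cdot Y+1=0$. This contradicts ${\rm II}(Y,Y)=0$.\qed

\subsection{Proof of Theorem B}

Let $x_0$ be a point where \eqref{eq} holds and $m(x_0)>0$. Then $R_{x_0}$ meets both $\U$ and $\V$. In case \eqref{cb} we also assume that $x_0$ is not exceptional in Lemma \ref{lem-graze} for the boundary in question. We prove \eqref{H} for $\chi g$, where $\chi$ is any cutoff supported close enough to the segment $K=R_{x_0}\cap\{|X|\le L\}$. The proof for $\chi f$ is the same.

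In case \eqref{cc} the estimate is immediate. Otherwise write $\V=\{\psi<0\}$. Here $\psi$ is convex and Lipschitz in case \eqref{ca}, and is a $C^2$ defining function in case \eqref{cb}. Put $\delta=|x-x'|+|p-p'|$. Only $|s|\le C$ contribute to \eqref{H}. The values of $s$ for which the two points are both in $\V$, or both outside, contribute at most $C\delta^\alpha$. For the remaining values
\begin{equation}\label{sub}
|\psi(x+sY(p))|\le C\delta .
\end{equation}

In case \eqref{ca} the function $s\mapsto\psi(x+sY(p))$ is convex and takes a value below $-c$. For small $\delta$, the set \eqref{sub} therefore consists of at most two intervals, on which the slope is bounded away from zero. Its length is at most $C\delta$.

In case \eqref{cb} we have $|\psi|+|\p_Y\psi|+|\p^2_Y\psi|\ge c$ in a convex neighbourhood of $K$, for all $Y$ near $Y(Dw(x_0))$. Take $\chi$ supported in this neighbourhood. By uniform continuity, the relevant part of each line splits into a bounded number of intervals, on each of which one of the three terms is at least $c/4$. On each interval the set \eqref{sub} has length at most $C\delta^{1/2}\le C\delta^\alpha$.\qed

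\section{Freezing the nonlocal terms}\label{sec-freeze}

Let $x_0$ be as in Theorem C, and put $p_0=Dw(x_0)$, $A_0=D^2w(x_0)$, $k_0=\kl(x_0)$. By the closedness statement in Lemma \ref{lem-ray}, $\chi=1$ on $R_x\cap\{|X|\le L\}$ for all $x$ near $x_0$. So replacing $f,g$ by $\chi f,\chi g$ changes neither side of \eqref{eq} near $x_0$. We make this replacement here and in Section \ref{sec-C}.

By Lemma \ref{lem-I} we can fix $\eta_0>0$ with the following property. In the region
\[
|z-x_0|,\ |p-p_0|,\ |A-A_0|\le2\eta_0,\qquad k\ge k_0-\eta_0,
\]
equation \eqref{eq} holds at a.e.\ $z$, estimate \eqref{H} is valid, $|p|\le\ell'$, $|A|\le2$, and
\begin{equation}\label{pos}
I^+(z,p,A,k)\ge m(x_0)/2 .
\end{equation}
We also fix $\beta\in(\alpha,1)$. Constants may now depend on $x_0$ and on these choices.

\subsection{Quadratic approximations}

\begin{definition}\label{def-app}
A polynomial $P$ of degree at most two is an $(\eps,r)$-approximation at $z$ if
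\[
|w(y)-P(y)|\le\eps r^2\max\big(1,|y-z|/r\big)^{2+\beta}\qquad\text{for all }y\in\R^n .
\]
We write $p=DP(z)$, $A=D^2P$ and
\[
\kl_r=\inf_{|y-z|\ge2r}k(z,p;y),\qquad\ku_r=\sup_{|y-z|\ge2r}k(z,p;y).
\]
The approximation is admissible if $|z-x_0|,|p-p_0|,|A-A_0|\le\eta_0$ and $\kl_r\ge k_0-\eta_0$.
\end{definition}

Let $P$ be an $(\eps,r)$-approximation at $z$ with $|p|\le\ell'$, $|A|\le2$ and $r\le\eps\le1$. Put $e=w-P$. In $B_r(z)$ we have $|e|\le r^2$ and $|D^2e|\le3$, whence
\begin{equation}\label{grad}
|Dw(x)-p|\le Cr\qquad\text{for }x\in B_r(z).
\end{equation}
Let $x\in B_r(z)$ and $h=y-x$. By \eqref{grad}, the denominator $\mathsf D$ in \eqref{k} differs from $G(p)h\cdot h$ by at most $C(r+|h|)|h|^2$. Both quantities are comparable to $|h|^2$. Hence for any vector $p'$
\begin{equation}\label{kexp}
k(x,p';y)=\frac{Ah\cdot h}{G(p)h\cdot h}+\frac{2\,[e(y)-e(x)-(p'-DP(x))\cdot h]}{\mathsf D}+O(r+|h|).
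\end{equation}
The first term on the right lies between $\kappa_1(p,A)$ and $\kappa_n(p,A)$.

\subsection{Inequalities at contact points}

Let $v\in C^{1,1}(\ol B_2)$. We call $\xi\in B_1$ a {\it lower $N$-contact point} of $v$ if
\[
v(\zeta)\ge v(\xi)+Dv(\xi)\cdot(\zeta-\xi)-N|\zeta-\xi|^2\qquad\text{for all }\zeta\in\ol B_2 .
\]
An {\it upper $N$-contact point} of $v$ is a lower one of $-v$.

\begin{definition}\label{def-S}
Let $a$ be a symmetric matrix and $b\in\R$. We write $v\in\mathcal S(a,b,N,\omega)$ if the following hold for almost every $\xi\in B_1$ and every symmetric $H$ with $|H|\le N$:
\begin{itemize}
\item[(i)] if $\xi$ is a lower $N$-contact point and $H\le D^2v(\xi)$, then $\tr(aH)+b\le\omega$;
\item[(ii)] if $\xi$ is an upper $N$-contact point and $H\ge D^2v(\xi)$, then $\tr(aH)+b\ge-\omega$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem-freeze}
Let $P$ be an admissible $(\eps,r)$-approximation at $z$, where $r\le\eps$ and $\eps$ is small. Put
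\[
v(\xi)=\frac{(w-P)(z+r\xi)}{\eps r^2}.
\]
There are a matrix $a$ with $c\,\Id\le a\le C\,\Id$ and a number $b$ such that, for every $1\le N\le1/\eps$,
\[
v\in\mathcal S(a,b,N,\omega)\qquad\text{with}\quad\omega=C_N\big(\eps^{(1-\beta)/4}+r^\alpha/\eps\big).
\]
\end{lemma}

\pr Consider the frozen operator
\[
\Phi(B)=I^+(z,p,B,\kl_r)-I^-(z,p,B,\ku_r).
\]
Let $a=a^++a^-$ be its derivative at $A$, and let $b=\Phi(A)/\eps$. The bounds on $a$ follow from Lemma \ref{lem-I}(iii) and \eqref{pos}.

Let $\xi$ be a lower or upper $N$-contact point such that \eqref{eq} holds at $x=z+r\xi$, and let $|H|\le N$. Since $|v|\le8$ in $\ol B_2$, the contact property gives $|Dv(\xi)|\le C_N$. Thus $|De(x)|\le C_N\eps r$. We write
\[
A'=A+\eps H,\qquad\kappa_i'=\kappa_i(p,A'),\qquad i^\pm(k)=I^\pm(z,p,A',k).
\]
Note that $|\kappa_i'-\kappa_i(p,A)|\le C_N\eps$.

\smallskip
1) {\it Points $y$ with $\rho:=|y-z|\ge2r$.} Apply \eqref{kexp} to the pairs $(x,Dw(x))$ and $(z,p)$. In both cases the square bracket is at most $C_N\eps(\rho/r)^\beta\rho^2$ in absolute value. Hence $k(x,y)$ and $k(z,p;y)$ both lie in $[\kappa'_1-\eta,\kappa'_n+\eta]$, where
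\[
\eta=C_N\big(\eps(\rho/r)^\beta+\rho\big).
\]
By \eqref{klip} and \eqref{grad} they differ by at most $Cr/\rho$. Lemma \ref{lem-I}(ii) now gives
\[
|i^\pm(k(x,y))-i^\pm(k(z,p;y))|\le C\min(\eta^2,\eta r/\rho).
\]
If $\rho/r\le\eps^{-1/4}$, then $\eta^2\le C_N\eps^{3/2}$ because $r\le\eps$. If $\rho/r\ge\eps^{-1/4}$, then $\eta r/\rho\le C_N(\eps^{1+(1-\beta)/4}+r)$. Put
\[
\mu=\eps^{1+(1-\beta)/4}+r^\alpha .
\]
In both cases we have shown that
\begin{equation}\label{far}
|i^\pm(k(x,y))-i^\pm(k(z,p;y))|\le C_N\mu .
\end{equation}
The function $i^+$ is continuous and nondecreasing, and $i^-$ is continuous and nonincreasing. Therefore
\begin{equation}\label{inf}
i^+(\kl(x))=\inf_{y\ne x}i^+(k(x,y)),\qquad i^-(\ku(x))=\inf_{y\ne x}i^-(k(x,y)).
\end{equation}
Restricting these infima to $\rho\ge2r$ and using \eqref{far}, we obtain
\begin{equation}\label{easy}
i^+(\kl(x))\le i^+(\kl_r)+C_N\mu,\qquad i^-(\ku(x))\le i^-(\ku_r)+C_N\mu .
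\end{equation}

\smallskip
2) {\it Points $y$ with $|y-z|<2r$.} Suppose that $\xi$ is a lower contact point. For $p'=Dw(x)$ the square bracket in \eqref{kexp} is then at least $-N\eps|h|^2$. Hence $k(x,y)\ge\kappa'_1-C_N\eps$. We apply Lemma \ref{lem-I}(ii) to $k(x,y)$ and $\max(k(x,y),\kl_r)$ and find
\[
i^+(k(x,y))\ge i^+(\kl_r)-C_N\eps^2 .
\]
Together with \eqref{far} and \eqref{inf} this yields
\begin{equation}\label{low}
i^+(\kl(x))\ge i^+(\kl_r)-C_N\mu .
\end{equation}
If $\xi$ is an upper contact point, then $k(x,y)\le\kappa'_n+C_N\eps$, and in the same way
\begin{equation}\label{up}
i^-(\ku(x))\ge i^-(\ku_r)-C_N\mu .
\end{equation}

\smallskip
3) {\it Conclusion.} Let $\xi$ be a lower contact point and $H\le D^2v(\xi)$, so that $A'\le D^2w(x)$. Equation \eqref{eq} and Lemma \ref{lem-I}(i) give
\[
I^+(x,Dw(x),A',\kl(x))\le I^-(x,Dw(x),A',\ku(x)).
\]
By \eqref{grad} and Lemma \ref{lem-I}(iv), it follows that $i^+(\kl(x))\le i^-(\ku(x))+Cr^\alpha$. From \eqref{low} and the second inequality in \eqref{easy} we get $\Phi(A')\le C_N\mu$.

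At an upper contact point with $H\ge D^2v(\xi)$ we have instead $i^+(\kl(x))\ge i^-(\ku(x))-Cr^\alpha$. Then \eqref{up} and the first inequality in \eqref{easy} give $\Phi(A')\ge-C_N\mu$.

Finally, $|\Phi(A')-\eps(b+\tr(aH))|\le C_N\eps^2$ by Lemma \ref{lem-I}(iii). Dividing by $\eps$ finishes the proof.\qed

\section{An approximation lemma}\label{sec-appr}

Definition \ref{def-S} gives no information away from contact points. The next lemma shows that none is needed.

\begin{lemma}\label{lem-appr}
Let $v_j\in C^{1,1}(\ol B_2)$ with $|v_j|\le8$, let $a_j\to a>0$, and let $b_j\in\R$. Suppose that for every $N\ge1$ and $\omega>0$ we have $v_j\in\mathcal S(a_j,b_j,N,\omega)$ for all large $j$. Then along a subsequence $b_j\to b$ with $|b|\le200\tr a$, and $v_j$ converges locally uniformly in $B_1$ to a smooth solution of
\begin{equation}\label{lin}
\tr(aD^2v)+b=0 .
\end{equation}
\end{lemma}

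\pr 1) Let $\varphi\in C^2(\ol B_2)$ with $|D^2\varphi|\le N$, and let $v_j\in\mathcal S(a_j,b_j,N,\omega)$. Suppose that all minimum points of $v_j-\varphi$ in $\ol B_2$ lie in an open set $O\subset B_1$. We claim that
\begin{equation}\label{test}
\tr(a_jD^2\varphi(\xi))+b_j\le\omega\qquad\text{for some }\xi\in O.
\end{equation}
Indeed, for all small vectors $l$ the minimum points of $v_j-\varphi-l\cdot\xi$ lie in $O$. The Lipschitz map $D(v_j-\varphi)$ sends the set of these points onto a ball, so this set is not null. Each of its points is a lower $N$-contact point, and $D^2\varphi\le D^2v_j$ at almost all of them. This proves \eqref{test}.

Taking $\varphi=-100|\xi|^2$ gives $\limsup b_j\le200\tr a$. By symmetry $\liminf b_j\ge-200\tr a$. So we may assume that $b_j\to b$.

\smallskip
2) Pass to a subsequence along which $\inf_Bv_j$ and $\sup_Bv_j$ converge for every $B$ in a countable base of the topology of $\ol B_2$. Define
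\[
v_*(\xi)=\sup_{B\ni\xi}\lim_j\inf_Bv_j,\qquad v^*(\xi)=\inf_{B\ni\xi}\lim_j\sup_Bv_j .
\]
These functions are lower and upper semicontinuous, respectively.

Let a quadratic polynomial touch $v_*$ locally from below at $\xi_0\in B_1$. Subtracting a large multiple of $|\xi-\xi_0|^4$, we get $\varphi$ such that $\xi_0$ is the only minimum point of $v_*-\varphi$ in $\ol B_2$. The minimum points of $v_j-\varphi$ then tend to $\xi_0$, and \eqref{test} gives $\tr(aD^2\varphi(\xi_0))+b\le0$. Thus $v_*$ is a viscosity supersolution of \eqref{lin} in $B_1$. Likewise $v^*$ is a subsolution. After a linear change of variables, $v^*-v_*$ is therefore a nonnegative subharmonic function.

\smallskip
3) We show that $v^*=v_*$ almost everywhere in $B_1$. Fix $\tau<1$ and a large number $M$. Let $E_j^-$ be the set of all minimum points in $\ol B_2$ of the functions
\[
\xi\mapsto v_j(\xi)+\tfrac M2\,a^{-1}(\xi-\zeta)\cdot(\xi-\zeta),\qquad\zeta\in\ol B_\tau .
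\]
For large $M$ this is a compact subset of $B_1$, and it consists of lower $M|a^{-1}|$-contact points. Its image under the Lipschitz map $\xi\mapsto\xi+M^{-1}aDv_j(\xi)$ is $\ol B_\tau$.

At almost every point of $E_j^-$ the eigenvalues $\lambda_i$ of $a^{1/2}D^2v_j\,a^{1/2}$ satisfy $\lambda_i\ge-M$. Put $b_0=|b|+1$. Let $H\le D^2v_j$ be the matrix obtained by replacing each $\lambda_i$ with $\min(\lambda_i,nM+b_0)$. It is bounded independently of $j$. So for large $j$ our hypothesis gives
\[
\sum_i\min(\lambda_i,nM+b_0)=\tr(aH)\le b_0 .
\]
If some $\lambda_i$ were truncated, the sum would be at least $M+b_0$. Hence $\sum_i\lambda_i\le b_0$. The Jacobian of the map above is $\prod_i(1+\lambda_i/M)\le\exp(b_0/M)$, and the area formula gives $|E_j^-|\ge\exp(-b_0/M)|B_\tau|$.

The set $E_j^+$, defined in the same way for $-v_j$, obeys the same bound. So the points which belong to $E_j^-\cap E_j^+$ for infinitely many $j$ form a set of measure at least
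\[
2\exp(-b_0/M)|B_\tau|-|B_1| .
\]
At such a point $\xi$ we have $|v_j(\zeta)-v_j(\xi)|\le C_M|\zeta-\xi|$ in $\ol B_2$ for infinitely many $j$. By the choice of the subsequence in 2), this implies $v^*(\xi)=v_*(\xi)$. Now let $M\to\infty$ and then $\tau\to1$.

\smallskip
4) By 2), 3) and the mean value inequality, $v^*=v_*$ everywhere in $B_1$. So $v_j$ converges locally uniformly to a viscosity solution of \eqref{lin}, and such a solution is smooth.\qed

\section{Proof of Theorem C}\label{sec-C}

\subsection{Improvement of the approximation}

\begin{proposition}\label{prop-step}
There are $\theta,\delta\in(0,\frac12)$ with the following property. Let $P$ be an admissible $(\eps,r)$-approximation at $z$, with $\eps\le\delta$ and $r^\alpha\le\delta\eps$. Then there is a $(\theta^\alpha\eps,\theta r)$-approximation $P'$ at $z$, and
\begin{equation}\label{incr}
r^{-2}|(P'-P)(z)|+r^{-1}|D(P'-P)(z)|+|D^2(P'-P)|\le C\eps .
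\end{equation}
\end{proposition}

\pr Once $P'$ exists, we have $|P'-P|\le C\eps r^2$ in $B_r(z)$, and \eqref{incr} follows. Let $\theta$ be the constant fixed below, and suppose that no $\delta$ works. Then there are admissible $(\eps_j,r_j)$-approximations $P_j$ at points $z_j$, with $\eps_j\to0$ and $r_j^\alpha/\eps_j\to0$, for which no $P'$ exists. The rescaled functions $v_j$ of Lemma \ref{lem-freeze} satisfy
\[
|v_j(\xi)|\le\max(1,|\xi|)^{2+\beta}\qquad\text{in }\R^n.
\]
By Lemmas \ref{lem-freeze} and \ref{lem-appr}, a subsequence converges uniformly in $B_{1/2}$ to a solution $v$ of \eqref{lin} in $B_1$. Here $|v|\le1$, $c\,\Id\le a\le C\,\Id$ and $|b|\le C$. Hence $\|v\|_{C^3(B_{1/2})}\le C$.

Let $Q$ be the second order Taylor polynomial of $v$ at $0$. Then $|v_j-Q|\le o(1)+C|\xi|^3$ in $B_{1/2}$, and $|v_j-Q|\le C|\xi|^{2+\beta}$ outside $B_{1/2}$. So for large $j$
\[
|v_j-Q|\le C_1\max(\theta,|\xi|)^{2+\beta}\qquad\text{in }\R^n,
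\]
where $C_1$ depends neither on $\theta$ nor on the sequence. We fix $\theta$ so that $C_1\theta^{\beta-\alpha}\le1$. Then $P_j(y)+\eps_jr_j^2Q((y-z_j)/r_j)$ is a $(\theta^\alpha\eps_j,\theta r_j)$-approximation at $z_j$, a contradiction.\qed

\subsection{Iteration}

Let $P^0$ be the second order Taylor polynomial of $w$ at $x_0$. Then
\[
|w(y)-P^0(y)|\le\vartheta(|y-x_0|)\,|y-x_0|^2,
\]
where $\vartheta$ is bounded and nondecreasing and $\vartheta(0+)=0$. Let $\eps_0\le\delta$ be a small number, to be fixed below. Choose $r_0$ so small that $r_0^\alpha\le\delta\eps_0$ and
\[
4\vartheta(2\rho)\le\eps_0(\rho/r_0)^\beta\qquad\text{for all }\rho\ge r_0.
\]
Fix $z$ with $|z-x_0|\le\eps_0r_0$. Then $P^0$ is an $(\eps_0,r_0)$-approximation at $z$. By \eqref{klip} with $x=x_0$,
\begin{equation}\label{start}
k(z,DP^0(z);y)\ge k_0-C\eps_0\qquad\text{for }|y-z|\ge2r_0 .
\end{equation}
So $P^0$ is admissible if $\eps_0$ is small.

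Put $r_j=\theta^jr_0$ and $\eps_j=\theta^{j\alpha}\eps_0$, and note that $r_j\le r_j^\alpha\le\delta\eps_j$. Suppose that Proposition \ref{prop-step} has been applied $j\ge1$ times, producing $(\eps_i,r_i)$-approximations $P^i$ at $z$ for $i\le j$. We check that $P^j$ is admissible. Write $p^i=DP^i(z)$ and $A^i=D^2P^i$. Summing \eqref{incr} gives, for $i\le j$,
\begin{equation}\label{drift}
|p^i-p_0|+|A^i-A_0|\le C\eps_0,\qquad|p^j-p^i|\le C\eps_ir_i .
\end{equation}
Let $|y-z|\ge2r_j$, and let $i$ be the smallest index with $|y-z|\ge2r_i$. By \eqref{drift},
\[
|k(z,p^j;y)-k(z,p^i;y)|\le C\eps_i .
\]
If $i=0$ we bound $k(z,p^i;y)$ by \eqref{start}. If $i\ge1$, then $|y-z|<2r_i/\theta$. In this case \eqref{kexp}, \eqref{drift} and \eqref{jac} give
\[
k(z,p^i;y)\ge\kappa_1(p^i,A^i)-C\eps_i\ge\kappa_1(p_0,A_0)-C\eps_0\ge k_0-C\eps_0 .
\]
Thus $k(z,p^j;y)\ge k_0-C\eps_0$ in both cases. None of the constants depends on $j$, $z$ or $\eps_0$. We fix $\eps_0$ so that $C\eps_0\le\eta_0$ here and in \eqref{drift}. Then $P^j$ is admissible, and the iteration continues for all $j$.

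By \eqref{incr}, the $P^j$ converge to a quadratic polynomial $P_z$ with
\[
|w(y)-P_z(y)|\le Cr_0^{-\alpha}|y-z|^{2+\alpha}\qquad\text{in }B_{r_0}(z).
\]
This holds for every $z\in B_{\eps_0r_0}(x_0)$ with the same constant. By Campanato's characterisation of H\"older spaces, $w$ is $C^{2,\alpha}$ near $x_0$.\qed

\section{Proof of Theorem D}

\subsection{Ray coordinates}

By Theorems B and C, almost every $x_0\in\{m>0\}$ has a neighbourhood in which $w$ is $C^{2,\alpha}$. We shrink it so that, for all its points $x$, estimate \eqref{H} applies to $(x,Dw(x))$ and $\chi=1$ on $R_x\cap\{|X|\le L\}$. Let $\Omega$ be the union of these neighbourhoods. Then $m=0$ a.e.\ outside $\Omega$.

The functions $\kl$ and $\ku$ are locally $C^{0,\alpha}$ in $\Omega$. Indeed, with $\hat h=h/|h|$,
\[
k(x,x+h)=\frac{2\int_0^1(1-t)\,D^2w(x+th)\hat h\cdot\hat h\,dt}{1-\big(\int_0^1Dw(x+th)\cdot\hat h\,dt\big)^2}
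\]
is $\alpha$-H\"older in $x$, uniformly for small $h$. For $|h|$ bounded away from zero, $k(x,x+h)$ is uniformly Lipschitz in $x$ by \eqref{wbd}. It follows that the set
\[
\mathcal D=\{(x,s)\in\Omega\times\R:\ 1+s\kl(x)>0,\ 1+s\ku(x)>0\}
\]
is open. By Lemma \ref{lem-ray} and \eqref{jac}, $\Psi$ is injective on $\mathcal D$ and has positive Jacobian $J$ there. So it is a locally $C^{1,\alpha}$ diffeomorphism of $\mathcal D$ onto an open set. By \eqref{area}, $\Psi(\mathcal D)$ contains almost every point of $\U\cup\V$.

For $(x,s)\in\Omega\times\R$ put
\[
M^-(x,s)=\int_{-\infty}^s\big((f\circ\Psi)J\,{\bf1}_{\mathcal D}\big)(x,t)\,dt,\qquad M^+(x,s)=\int_{-\infty}^s\big((g\circ\Psi)J\,{\bf1}_{\mathcal D}\big)(x,t)\,dt .
\]
These functions are locally $C^{0,\alpha}$, by \eqref{H} and the H\"older continuity of $D^2w$, $\kl$ and $\ku$. By \eqref{eq} and continuity, both equal $m(x)$ for large $s$, for every $x\in\Omega$.

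\subsection{The transport density and the potentials}

Let $\gamma$ be an optimal plan. By Theorem A and Lemma \ref{lem-ray}, $\gamma$-almost every pair has the form
\begin{equation}\label{pairs}
(\Psi(x,s),\Psi(x,s')),\qquad(x,s),(x,s')\in\mathcal D,\quad s<0<s'.
\end{equation}
For a continuous $\varphi$ define $\Theta(\Psi(x,s))=\int_0^s\varphi(\Psi(x,t))\,dt$. The inner integral in \eqref{sigma} equals $\Theta(Z)-\Theta(X)$. Changing variables and integrating by parts in $s$, we find
\[
\int\varphi\,\sigma=\int\Theta\,(g-f)=\int_{\mathcal D}(\varphi\circ\Psi)(M^--M^+)\,ds\,dx .
\]
Hence $\sigma=0$ a.e.\ outside $\Psi(\mathcal D)$, and
\[
\sigma\circ\Psi=(M^--M^+)/J\qquad\text{in }\mathcal D .
\]
Let $\mathcal R=\Psi(\mathcal D\cap\{M^->M^+\})$. This set is open and contains $(\U\cup\V)\cap\Psi(\mathcal D)$. The claims about $\sigma$ follow.

The union of the segments $[X,Z]$ with $(X,Z)\in\operatorname{spt}\gamma$ is compact and carries $\sigma$. So it contains $\mathcal R$. A transport segment through $\Psi(x,s)\in\mathcal R$ lies in $R_x$, and every potential $u$ increases along it at unit rate. As $u$ is $1$-Lipschitz, $Du(\Psi(x,s))=Y(Dw(x))$ at every point of $\mathcal R$ where $u$ is differentiable. The right hand side is a locally $C^{1,\alpha}$ function on $\mathcal R$. Hence $u$ is locally $C^{2,\alpha}$ there.

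\subsection{The monotone map}

Let $\mathcal D^-=\mathcal D\cap\Psi^{-1}(\U)$ and $\mathcal D^+=\mathcal D\cap\Psi^{-1}(\V)$. On these open sets consider the maps
\[
F^\pm(x,s)=(x,M^\pm(x,s)).
\]
The function $M^\pm$ is nondecreasing in $s$, and in $\mathcal D^\pm$ its derivative $\p_sM^\pm$ is continuous and positive. So $F^\pm$ maps $\mathcal D^\pm$ injectively onto an open set $\mathcal O^\pm$. Both $F^\pm$ and its inverse are locally $C^{0,\alpha}$.

For each $x$, the function $M^\pm(x,\cdot)$ sends the measure $\p_sM^\pm\,ds$ to Lebesgue measure on $(0,m(x))$. Therefore $\mathcal O^-$ and $\mathcal O^+$ are subsets of full measure in $\{(x,t):x\in\Omega,\ 0<t<m(x)\}$. So is $\mathcal O=\mathcal O^-\cap\mathcal O^+$. Put
\[
\U'=\Psi\big((F^-)^{-1}\mathcal O\big),\qquad\V'=\Psi\big((F^+)^{-1}\mathcal O\big),\qquad T=\Psi\circ(F^+)^{-1}\circ F^-\circ\Psi^{-1}.
\]
The sets $\U',\V'\subset\mathcal R$ are open and have full measure in $\U$ and $\V$. The map $T:\U'\to\V'$ is a homeomorphism, $T$ and $T^{-1}$ are locally $C^{0,\alpha}$, and $T_\#(f\,dX)=g\,dX$.

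It remains to identify $T$. Regard the ray coordinate $s$ as a function on $\Psi(\mathcal D)$. The cost of $T$ is $\int s\,(g-f)$, and by \eqref{pairs} this is also the cost of $\gamma$. So $T$ solves \eqref{MP}, and it is monotone by construction. By \eqref{pairs}, any monotone optimal map preserves the coordinate $x$. For almost every $x$ it is then a nondecreasing map sending $\p_sM^-ds$ to $\p_sM^+ds$. Such a map is unique up to null sets, so it agrees with $T$ almost everywhere. This completes the proof of Theorem D.\qed

\end{document}
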